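# The 4/3 conjecture holds for graphic TSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm that finds, in every connected graph, a traveling salesman tour of length at most 4/3 times the value of the subtour relaxation. The integrality gap of this relaxation on graph metrics is therefore exactly 4/3. The best previous upper bound, for both the gap and the approximation ratio, was 89/64.

## 1. Introduction

A *tour* of a connected graph $G=(V,E)$ is a multiset of edges forming a connected spanning multigraph with all degrees even. Its length is its number of edges. The subtour relaxation has value
$$L(G)=\min\{x(E):\ x\ge0,\ \ x(\delta(U))\ge2\text{ for all }\emptyset\ne U\subsetneq V\}.$$

The 4/3 conjecture (see [7]) says that the integrality gap of the subtour relaxation for metric TSP is 4/3. The standard lower bound is a graph metric. Two triangles joined by three disjoint paths of equal length have $L=n$, the number of vertices, while the shortest tour has length $4n/3-O(1)$.

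**Previous results.** The bound 4/3 was known for restricted graphs, including cubic graphs (Boyd, Sitters, van der Ster and Stougie [3]) and subcubic graphs (Mömke and Svensson [12]). For cubic graphs, Correa, Larré and Soto [4] went below 4/3, and Wigal, Yoo and Yu [18] reached 5/4. For arbitrary graphs, Christofides' ratio 3/2 was improved as follows.

| Authors | Ratio |
|---|---|
| Oveis Gharan, Saberi and Singh [14] | $3/2-\varepsilon$ |
| Mömke and Svensson [12] | $1.461$ |
| Mucha [13] | $13/9$ |
| Sebő and Vygen [16] | $7/5$ |
| Gupta, Sohrabi and Tunçel [10], November 2026 | $89/64\approx1.3906$ |

The last paper records that the conjecture remained open for graph metrics. We settle this case.

**Theorem 1.** *Every connected graph $G$ with at least two vertices has a tour of length at most $\frac43L(G)-\frac23$. Such a tour can be found in deterministic polynomial time.*

Traub, Vygen and Zenklusen [17] showed that an $\alpha$-approximation for graphic TSP yields an $(\alpha+\varepsilon)$-approximation for graphic $s$–$t$ path TSP. So that problem has a $(4/3+\varepsilon)$-approximation for every $\varepsilon>0$. We make no claim about general metrics.

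**Outline.** We compute a half-integral fractional 2-matching. Its support $F$ is subcubic and has at most $2(L-n)$ vertices of degree less than two. We extend $F$ to an acyclic structure, called a scheme, in which each vertex costs 4/3 in expectation and each source costs an extra 2/3. The term $L-n$ pays for sources at vertices of degree less than two. Sources at odd cycles and short cycles of $F$ are replaced by subgraphs that save 2/3 internally. When the extension fails, it exposes a subgraph that can be removed by induction.

The use of random perfect matchings comes from [2, 3, 12], and schemes develop the removable pairings of [12, 16]. Savings at short cycles appear in [3, 4], and rounding of fractional 2-matchings in [15]. Section 4 uses LP analogues of reductions for 2-edge-connected subgraphs [6].

**Standard tools.**

- **(T1)** The perfect matching polytope is given by $x\ge0$, $x(\delta(v))=1$, and $x(\delta(U))\ge1$ for odd $|U|$ [5]. A rational point in it can be decomposed into perfect matchings in polynomial time [9].
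- **(T2)** For distinct vertices $s,t$ of a 2-connected multigraph, there is an acyclic orientation with unique source $s$ and unique sink $t$ [11].
- **(T3)** $L(G)$ equals the value of the subtour LP, with degree equations, on the shortest-path metric of $G$ [8].

We identify vertex sets with induced subgraphs, and $|X|$ counts vertices. A vertex is *cubic* if it has degree 3. We write $\mu$ for the dimension of the cycle space.

A 2-edge-connected subcubic graph has no cut vertex. In a 2-edge-connected graph, a set with at most three leaving edges is connected. If $X$ is connected and its vertices have degree 2 or 3 in the ambient graph, then
$$\#\{\text{cubic vertices in }X\}=|\delta(X)|-2+2\mu(X).\tag{1}$$

## 2. Schemes

A random edge set $C$ of a multigraph is *uniform* if all its degrees are even and it contains each non-bridge with probability 2/3.

**Lemma 2.** *Every multigraph has a uniform $C$. If a cut consists of three non-bridges, then any uniform $C$ misses exactly one of them, each with probability 1/3.*

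*Proof.* Treat each 2-edge-connected component separately. Replace each vertex of degree $d$ by a $d$-cycle, obtaining a bridgeless cubic multigraph. By (T1), it has a random perfect matching with all marginals 1/3. Take the complement and contract the new cycles.

For the second statement, the number of missed edges is odd and has mean 1. ∎

A *tripod* in $G$ consists of a vertex set $U$, a *hub* $h\in U$, two *feet* $t_1,t_2\notin U$ (possibly equal), and three multisets of edges of $G[U\cup\{t_1,t_2\}]$ such that:

- their sets of odd-degree vertices are $\{h,t_1\}$, $\{h,t_2\}$ and $\{t_1\}\triangle\{t_2\}$;
- each multiset connects every vertex of $U$ to a foot;
- their total size is at most $4|U|-2$.

The vertices of $U-h$ are *hidden*.

A *scheme* on a vertex set $Y$ partitions $Y$ into a root $r$, *ordinary* vertices, and tripods. It comes with an acyclic digraph $S$ whose nodes are the non-hidden vertices and one auxiliary node $\omega$ per tripod. The arcs are as follows.

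- Each ordinary vertex has one or two outgoing arcs, which are edges of $G$.
- Each hub has one outgoing arc that is an edge of $G$, and one arc to its node $\omega$.
- Each $\omega$ has one arc to each of its two feet.

Thus every node has a directed path to $r$. An ordinary vertex $v$ is *fed* if some in-neighbor of $v$ is connected to $r$ in $S-v$. Connectivity always ignores directions.

**Lemma 3.** *A scheme on $Y$ with $b$ unfed ordinary vertices yields a tour of $G[Y]$ of length at most $\frac43(|Y|-1)+\frac23b$.*

*Proof.* Split every ordinary vertex $v$ into an arc $v^-v^+$, with the incoming arcs at $v^-$ and the outgoing arcs at $v^+$. If $v$ is fed, then $v^-v^+$ is not a bridge. Two arcs with a common tail lie on an undirected cycle, so no arc at an auxiliary node is a bridge. Take a uniform $C$ in this graph.

At an ordinary vertex $v$, select its outgoing arcs in $C$. If there are none, select two copies of one outgoing arc. This costs 1 if $v^-v^+\in C$ and 2 otherwise. The expected cost is 4/3 if $v$ is fed, and at most 2 in any case.

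At a tripod, $C$ contains exactly two of the three arcs at $\omega$. Select the multiset with the corresponding odd-degree vertices. Also select the hub's other outgoing arc if it lies in $C$. The expected cost is at most $(4|U|-2)/3+2/3=4|U|/3$.

All degrees in the selection are even. Induction along the acyclic order shows that every vertex is connected to $r$. ∎

For a connected graph $X$, let $\tau(X,T)$ be the minimum size of a connected spanning edge multiset whose set of odd-degree vertices is $T$. Define
$$\varphi(W;a,y)=\tau(W,\emptyset)+2\tau(W,\{a,y\}),\qquad \psi(X;u_0,u_1,u_2)=\sum_{i<j}\tau(X,\{u_i\}\triangle\{u_j\}).$$
We obtain tripods in two ways.

- **(P1)** If $\varphi(W;a,y)\le4|W|-6$, then $W-a$ is a tripod with hub $y$ and both feet equal to $a$.
- **(P2)** If $\psi(X;u_0,u_1,u_2)\le4|X|-6$ and the edges $u_1t_1,u_2t_2$ leave $X$, then $X$ is a tripod with hub $u_0$ and feet $t_1,t_2$. To see this, add each of these edges to two of the three multisets.

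## 3. A saving in subcubic graphs

Let $C$ be uniform in a 2-edge-connected multigraph $\Gamma$. For a subgraph $X$, put
$$\gamma(X)=\mu(X)-3\,\mathbb E\,\mu(C\cap X).$$
If $X$ is connected, join the components of $(V(X),C\cap X)$ by doubled edges. The result has $2(|X|-1)-|C\cap E(X)|+2\mu(C\cap X)$ edges. Hence
$$3\,\mathbb E\,\tau\big(X,\operatorname{odd}(C\cap X)\big)\le4|X|-4-2\gamma(X).\tag{2}$$

**Peeling.** Suppose $v\in X$ has degree at most 3 in $\Gamma$ and is incident with an edge $e$ outside $X$. Then $\gamma(X)\ge\gamma(X-v)$. Equality holds if $v$ is on no cycle of $X$. Otherwise
$$\gamma(X)-\gamma(X-v)=1-3\Pr(v\text{ is on a cycle of }C\cap X)\ge0,\tag{3}$$
because the event in (3) implies $e\notin C$.

**Lemma 4.** *Let $\Gamma$ be 2-edge-connected, and let $X$ be a set of vertices of degree at most 3. Suppose that $|\delta(X)|=3$, that $X$ contains a cycle, and that no subset of $X$ with two leaving edges contains a cycle. Then some uniform $C$ has $\gamma(X)>1/2$.*

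*Consequently $\psi(X;u_0,u_1,u_2)\le4|X|-6$, where the $u_i$ are the ends in $X$ of the three leaving edges.*

*Proof.* The consequence follows from (2), Lemma 2 and the integrality of $\psi$.

Choose a minimal subset of $X$ that has three leaving edges and contains a cycle. Its complement in $\Gamma$ is connected, so the rest of $X$ can be peeled off. We may therefore assume that $X$ is minimal.

Contract $\Gamma-X$ to a vertex $\rho$. A uniform set in the contracted graph extends to $\Gamma$: by Lemma 2, we can couple it with a uniform set of $\Gamma/X$ that misses the same edge of $\delta(X)$. Now suppress the vertices of degree 2.

By (1) and minimality, $\Gamma$ has become a simple 3-edge-connected cubic graph in which every 3-edge cut isolates a vertex. Also $X=\Gamma-\rho$ and $\mu(X)=(|X|-1)/2$.

Let $Q$ be a shortest cycle of $X$. If $|Q|\le5$, then $\Gamma-Q$ is connected, since each of its components needs three of the $|Q|$ edges leaving $Q$. We can then peel $X$ down to $Q$, so $\gamma(X)\ge\gamma(Q)$.

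*Case $|Q|=3$.* By Lemma 2, $C$ never contains $Q$. Thus $\gamma(Q)=1$.

*Case $|Q|=4$.* Write $Q=q_1q_2q_3q_4$, and let $e_i$ be the edge leaving $Q$ at $q_i$. Replace $Q$ by an edge $uv$, with $e_1,e_3$ at $u$ and $e_2,e_4$ at $v$. The new graph is bridgeless. Take a uniform set in it.

With probability 1/3 this set contains all four $e_i$. Otherwise it contains exactly one consecutive pair $e_i,e_{i+1}$, say with probability $p_i$. The marginals give $p_{i-1}+p_i=1/3$.

In the pair case, extend the set by $Q-q_iq_{i+1}$. In the other case, extend it by $\{q_1q_2,q_3q_4\}$ with total probability $p_1$, and by $\{q_2q_3,q_4q_1\}$ with total probability $p_2$. The result is uniform in $\Gamma$ and never contains $Q$. Again $\gamma(Q)=1$.

*Case $|Q|=5$.* The number of edges of $\delta(Q)$ missed by $C$ is odd and has mean 5/3. It equals 5 when $Q\subseteq C$. Hence $\Pr(Q\subseteq C)\le1/6$ and $\gamma(Q)\ge1/2$, for every uniform $C$. It remains to make one peeling step strict.

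Fix the peeling order. Let $v$ be the last vertex that lies on a cycle when it is peeled, and let $e$ be its edge outside the current graph. Such a vertex exists because $\mu(X)\ge2$.

The current graph has $\mu=2$. All its cycles through $v$ therefore contain a common subgraph $P$, which is either an ear of $Q$ or a cycle disjoint from $Q$. Since $X$ has girth 5, $v$ has a neighbor $v'\notin Q$ on $P$. Let $f$ be the edge at $v'$ outside $P$. Then $f\ne e$, and (3) is strict provided that $\Pr(e\notin C,\ f\in C)>0$.

The graph $\Gamma-e-f$ is connected and contains the odd cycle $Q$, so its incidence matrix has full row rank. Hence there is an edge vector $u$ with $u_e=1$, $u_f=0$, and sum zero at every vertex.

Every nontrivial odd cut has at least five edges. So for small $\varepsilon>0$, both vectors $\frac13\mathbf 1\pm\varepsilon u$ lie in the perfect matching polytope. Decompose both, average the two distributions, and let $C$ be the complement of the matching. Then $C$ is uniform, and some matching in the support contains $e$ but not $f$.

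*Case $|Q|\ge6$.* Take any uniform $C$; it is a 2-factor. The graph $\Gamma$ has no triangle, so the cycle of $C$ through $\rho$ uses at least three vertices of $X$. Thus $\mu(C\cap X)\le(|X|-3)/6$, which gives $\gamma(X)\ge1$. ∎

**Lemma 5.** *Let $W$ be 2-connected and subcubic, and not a cycle. Let $p$ have degree 2, and let $q\ne p$. Suppose no subset of $W-\{p,q\}$ with two leaving edges contains a cycle. If $q$ is cubic, suppose also that $q$ has a cubic neighbor and that $W$ has at least four cubic vertices. Then $\varphi(W;p,q)\le4|W|-6$.*

*Proof.* Let $\Gamma$ be $W$ with a new edge $pq$. Every subset of $W-q$ that contains a cycle has at least three leaving edges in $\Gamma$.

Suppose some such subset $X$ has exactly three. Lemma 4 gives a uniform $C$ with $\gamma(X)>1/2$. Contracting $X$ gives
$$\mu(W)=\mu(X)+\mu(W/X),\qquad \mu(C\cap W)\le\mu(C\cap X)+\mu\big(C\cap(W/X)\big).$$
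Thus $\gamma(W)\ge\gamma(X)+\gamma(W/X)$. Within $\Gamma/X$, we can peel $W/X$ down to $q$, starting at the image of $p$. So $\gamma(W/X)\ge0$. Now (2) gives $\varphi(W;p,q)<4|W|-5$, which suffices.

If $q$ has degree 2, this argument applies with $X=W-q$.

In the remaining case, $q$ is cubic and every subset of $W-q$ containing a cycle has at least four leaving edges in $\Gamma$. Let $e$ join $q$ to a cubic neighbor. If $e$ were in a 2-edge cut of $W$, the side avoiding $q$ would contain a cycle by (1), a contradiction. So $W-e$ is 2-connected and satisfies the hypotheses, with $q$ of degree 2. Apply the previous case to $W-e$. ∎

## 4. Two reductions

**Lemma 6.** *If $G$ is 2-connected, $pq\in E$, and $G-\{p,q\}$ is disconnected, then $L(G-pq)\le L(G)$.*

*Proof.* Let $x$ be optimal, and let $K_1,K_2,\dots$ be the components of $G-\{p,q\}$. Let $\lambda_i$ be the minimum $x$-value of a $p$–$q$ cut in the graph formed by the edges meeting $K_i$. Then $x_{pq}+\sum_i\lambda_i\ge2$.

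For each $i$, at most one of these cuts has value below 1. Otherwise the symmetric difference of two of their sides would be a nonempty subset of $K_i$ with cut value below 2. So we can raise $\lambda_i$ at unit cost, up to the value 1, by increasing a single edge.

Delete $pq$ and spend its weight on raising $\lambda_1$ and $\lambda_2$, until both are at least 1 or the weight is exhausted. Now $\sum_i\lambda_i\ge2$. Cuts that do not separate $p$ from $q$ have not decreased. ∎

In a 2-connected graph $G$, call a connected set $U\subsetneq V$ *reducible* if:

- $U$ is partitioned into a cycle $Z$ of length at least 4 and zero or more cycles of length at least 6;
- only two vertices $p,q$ of $U$ have neighbors outside $U$, and both lie on $Z$;
- $|Z|\le5$, or $G-U$ is disconnected.

**Lemma 7.** *If $G$ has a reducible set, then the bound of Theorem 1 for $G$ follows from the bound for graphs with fewer edges.*

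*Proof.* A cycle of length $\ell\ge6$ can be attached to an adjacent tour by a doubled edge, at total cost $\ell+2\le4\ell/3$. We treat the cycles of $U$ other than $Z$ in this way.

Put $K=U-\{p,q\}$ and let $x$ be optimal. The edges meeting $K$ have total weight at least
$$|K|+\tfrac12x(\delta(K))\ge|U|-1.\tag{4}$$

Suppose $|Z|\le7$. By (4), $L(G/U)\le L(G)-(|U|-1)$. To lift a tour of $G/U$, we need a connected spanning multiset on $Z$ with odd set $\emptyset$ or $\{p,q\}$. For the first, use $Z$. For the second, double the shorter $p$–$q$ arc of $Z$ and delete both copies of one of its edges.

For $|Z|=4,5,6,7$, this costs at most $4,5,7,8$ respectively. That is at most $\frac43(|Z|-1)$, except for an excess of 1/3 when $|Z|=6$. In that case $G/U$ has at least two blocks. Applying the bound to each block saves a further 2/3, because their $L$-values sum to at most $L(G/U)$.

Suppose $|Z|\ge8$. Restrict $x$ to $G-K$, and add weight $x(\delta(K))/2$ to a possibly new edge $pq$. This is feasible, so (4) and Lemma 6 give $L(G-K)\le L(G)-|K|$. Adding $Z$ and the other cycles to a tour of $G-K$ costs at most $|Z|+\frac43(|U|-|Z|)\le\frac43|K|$. ∎

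## 5. The skeleton

A *circuit* of a graph $F$ will mean a component of $F$ that is a cycle.

**Lemma 8.** *Let $G$ be simple and 2-connected, with $n\ge4$ vertices, and suppose that Lemma 6 applies to no edge. We can construct a 2-connected graph $G'$ on $n$ vertices and a spanning subcubic subgraph $F$ with at least one edge. The edges of $F$ are labelled full or half, and the following hold.*

- **(F1)** *The half edges form vertex-disjoint odd cycles, whose vertices are exactly the cubic vertices of $F$.*
- **(F2)** *No triangle of $F$ has two or more full edges.*
- **(F3)** *At most $2(L(G)-n)$ vertices have degree at most 1 in $F$.*
- **(F4)** *Every tour of $G'$ yields a tour of $G$ that is no longer. A reducible set of $G'$ made of circuits of $F$ is also reducible in $G$.*

*Proof.* Let $z$ be an optimal vertex of
$$\max\{z(E):\ 0\le z\le1,\ \ z(\delta(v))\le2\text{ for all }v,\ \ z(T)\le2\text{ for all triangles }T\}.$$
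The restriction to $E$ of an optimal solution in (T3) is feasible here. That solution has total weight $n$, and nonadjacent vertices have distance at least 2. Hence $z(E)\ge2n-L(G)$.

Choose a maximal family $\mathcal T$ of vertex-disjoint triangles with $z(T)=2$. Consider the polytope defined by the bounds, the degree inequalities, and the equations $z(T)=2$ for $T\in\mathcal T$.

In this polytope, for $T=uvw\in\mathcal T$, the weight leaving $T$ at $u$ is at most $z_{vw}$. This implies the inequality of every triangle that meets $T$. All remaining triangle inequalities are slack at $z$. So $z$ is a vertex of this polytope.

Replace the edges of each $T=uvw\in\mathcal T$ by a star with a new center $c$. Give $cu$ the value $1-z_{vw}$, and similarly for $cv$ and $cw$. The constraints become degree exactly 1 at $c$, and degree at most 1 at $u,v,w$.

We now have a vertex of a fractional $b$-matching polytope. Its fractional edges have value 1/2 and form disjoint odd cycles on vertices with tight constraints (cf. [1]). Indeed, a component of fractional edges has no more edges than tight vertices, and each of its tight vertices meets at least two of these edges. So it is a cycle, and linear independence forces its length to be odd.

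If the star of $T$ is integral, restore $T$ with its original values. Otherwise an odd cycle passes through the star, say along $u,c,v$. In this case, contract $uv$ in $G$ to a vertex $g$, merge parallel edges, and subdivide $gw$ by a new vertex $m$. Give $gm$ and $mw$ value 1. The odd cycle now passes through $g$ and is shorter by two. It still has length at least 3, since $uv$ was not an edge of the graph with stars.

Let $G'$ be the resulting graph and $F$ the support. Call edges of value 1 full, and edges of value 1/2 half. The graph $G'$ is 2-connected because $G-\{u,v\}$ is connected for every contracted edge.

Property (F1) holds by construction. For (F2), a triangle with two full edges has weight more than 2, so it would have to contain some $g$ or $m$. It would then contain the nonexistent edge $gw$. The number of vertices and the total weight are unchanged, so the degree deficiencies sum to $2n-2z(E)$. This gives (F3).

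The modifications involve no vertex of a circuit, which gives the second part of (F4). To lift a tour, delete its edges at $m$, of which there are at least two, and uncontract $g$. Then repair the triangle as follows.

- If two of $u,v,w$ now have odd degree, join them by the two-edge path through the third.
- Otherwise $gm$ and $mw$ both had even multiplicity. Add the triangle if both were used, and two copies of $uv$ if only one was used. ∎

A *blob* is a 2-connected block of $F$ with at least three vertices, or a single vertex in no such block. Since $F$ is subcubic, the blobs partition the vertices, and edges of $F$ between blobs are bridges of $F$.

A blob that contains a half edge is a *web*. By (F1), every cycle of full edges is a circuit. So each blob is a single vertex of $F$-degree at most 2, a circuit of length at least 4, or a web.

## 6. Schemes for webs

A *chunk* of a 2-connected subcubic graph is a 2-connected induced subgraph with exactly two leaving edges. The ends of these edges in the chunk are distinct. We call them its *boundary* vertices, and the others its *inner* vertices.

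We use the following observation.

**(C)** If a set $X$ has two leaving edges and contains a cubic vertex, then $X$ contains a chunk with no inner vertex incident with $\delta(X)$.

Indeed, $X$ contains a cycle by (1). Its 2-edge-connected components form a chain between the two leaving edges, and any nontrivial one is such a chunk.

**Lemma 9.** *Let $D$ be a web. Either let $W=D$ and let $a,y$ be any two distinct vertices, or let $W$ be a chunk of $D$ with boundary vertices $a,y$. Call $a,y$ the poles. Mark any set of non-poles that includes every non-pole of degree 3 in $F$ and degree 2 in $W$. Add a new edge $g=ya$. Then $W+g$ has a scheme with root $a$ such that:*

- **(S1)** *$g$ is an arc leaving $y$, and the scheme is 2-connected, with at least three nodes;*
- **(S2)** *no marked vertex is hidden, and every ordinary vertex without an incoming arc is marked.*

*Proof.* Use induction on $|W|$. Degrees refer to $W$ unless stated otherwise. Every cubic vertex has two half edges. The other end of a half edge is a pole, a cubic vertex, or a marked vertex.

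A *branch* is a component $K$ of $W-\{a,y\}$. It has edges to both poles. Let $K^*$ consist of $K$ and these edges, with the poles identified to one vertex $\sigma$. Then $K^*$ is bridgeless and has no cut vertex.

Call $K$ *solved* if we have a scheme on $K^*$ with root $\sigma$ that has no cut vertex, satisfies (S2), and sends an arc to each original pole. We can solve $K$ in each of the following situations.

**(a) $K$ contains a marked vertex of degree 2.** Orient $K^*$ from this vertex to $\sigma$ by (T2). Every other vertex of $K$ has an incoming arc, and hence at most two outgoing arcs.

**(b) Some chunk $W_1$ of $W$ has its inner vertices in $K$ and contains at most one pole.** Let its boundary vertices be $u,v$, where $v$ is not a pole. Note that $W_1$ is also a chunk of $D$.

Replace $W_1$ by an edge $uv$, and orient as in (a) with source $v$. Then replace the arc $vu$ by the inductively obtained scheme for $W_1$ with root $u$. The other arc leaving $v$ plays the role of the added edge. By (S1), this substitution creates no cut vertex.

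**(c) $K$ has no marked vertex, (b) fails, and some $X\subseteq K$ with three leaving edges contains a cycle.** Contract $X$, and orient from the contracted vertex to $\sigma$. By (C), Lemma 4 applies to $X$. So (P2) lets us replace the contracted vertex by a tripod.

Consider the branches not solved by (a)–(c). Call such a branch *bare* if it has no cubic vertex, and *hard* otherwise. A bare branch forms an $a$–$y$ path of full edges. There is at most one, since a web contains no cycle of full edges.

A hard branch $K$ has the following property.

**(∗)** If $J\subseteq K$ is connected and contains a cubic vertex, then at least two edges leaving $J$ do not end at $a$. The same holds for $y$.

Otherwise either $J$ has two leaving edges, or $J+a$ has two leaving edges, one of them at $a$. In both cases (C) gives situation (b).

In particular, a hard branch has at least two edges to each pole. So there is at most one hard branch.

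**Case 1: there is no hard branch.** If some branch is solved, combine the solved branches, add $g$, and direct the bare path, if there is one, from $y$ to $a$. The vertex $y$ has an incoming arc and at most two outgoing arcs. Each branch is attached to both poles, so (S1) holds.

If no branch is solved, then $W$ is a bare path together with an edge $ay$. By (F2), $|W|\ge4$. Thus
$$\varphi(W;a,y)\le|W|+2(|W|-1)\le4|W|-6,$$
and we use the tripod (P1).

**Case 2: the hard branch $K$ contains a marked vertex $s$.** Since (a) fails, $s$ is cubic. Its half edges $f_1,f_2$ lead to poles or cubic vertices. Neither lies in a 2-edge cut of $K^*$, since otherwise (C) would give (b). So each $K^*-f_i$ is bridgeless.

Suppose $K-f_i$ is connected for some $i$. This includes the case that $f_i$ ends at a pole. Then $K^*-f_i$ has no cut vertex and still has edges to both poles. Orienting it from $s$ solves $K$, and we finish as in Case 1.

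Otherwise, let $K_i$ be the component of $K-f_i$ that does not contain $s$. By (∗), both $K_1$ and $K_2$ have edges to both poles. The third edge at $s$ leads to a pole or to a third component of $K-s$. Thus $K$ has at least five edges to the poles and is the only branch.

Since $y$ has degree at most 3, we may assume that $K_1$ has exactly one edge to $y$. Delete $f_1$. Orient $K-K_1$ from $s$ to the poles as in (a). Orient the 2-connected graph formed by $K_1$, its edges to the poles, and $g$ from $y$ to $a$. Now $y$ has exactly two outgoing arcs, and an incoming arc from $K_2$. Both (S1) and (S2) hold.

**Case 3: the hard branch $K$ has no marked vertex.** Obtain $W'$ from $W$ by deleting any solved branch and any edge $ay$. It suffices to prove
$$\varphi(W';a,y)\le4|W'|-6.\tag{5}$$
We can then combine the tripod (P1) with the solved branch, if there is one.

The graph $W'$ is 2-connected. To see this, suppose something was deleted. Then $K$ has exactly two edges to each pole. A bridge of $W'$ would lie in $K$ and separate the poles, contradicting (∗).

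Since (b) and (c) fail, every subset of $W'-\{a,y\}$ containing a cycle has at least four leaving edges. By (1), $K$ has at least two cubic vertices.

If some pole has degree 2 in $W'$, then Lemma 5 gives (5). Its extra hypotheses hold if the other pole is cubic: one of that pole's half edges leads to a cubic vertex of $K$, and the number of cubic vertices is even.

Finally, suppose both poles are cubic in $W'$. Then $W'=W=D$, the poles are nonadjacent, and every vertex on a half edge of $D$ is cubic in $D$. These vertices are even in number and are partitioned into odd cycles. So there are at least six.

Let $e=yw$ be a half edge. It lies in no 2-edge cut, since (C), applied to the side avoiding $a$, would give (b). So $W-e$ is 2-connected and has at least four cubic vertices. One of the two half-edge neighbors of $a$ differs from $w$ and remains cubic. Lemma 5 applies to $W-e$ with $p=y$ and $q=a$, and gives (5). ∎

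## 7. Extending the skeleton to a scheme

In this section we write $G$ for the graph $G'$ of Lemma 8. A component of $F$ is *long* if it is a circuit of length at least 6.

**Proposition 10.** *Let $d$ be the number of vertices of degree at most 1 in $F$. We can find either a reducible set made of circuits of $F$, or a tour of length at most $\frac43(n-1)+\frac23d$.*

### 7.1 Invariants

We grow a union of blobs $Y$ and a graph $H$ on $Y$. The graph $H$ consists of these blobs and of directed edges of $G$, called arcs, between them.

Start with the blob of a vertex $r$ that is not isolated in $F$. This is the *root blob*, and $r$ is its *exit*. Every later blob is either *transit* or *special*. A transit blob has exactly one outgoing arc, whose tail is its exit. Special blobs have no exit. We maintain four invariants.

- **(H1)** Each component of $F$ meets $Y$ in a connected, possibly empty, subgraph contained in $H$.
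- **(H2)** Contracting the blobs makes $H$ acyclic, with the root blob as its only sink.
- **(H3)** Each transit blob $B$ has an incoming arc whose tail is connected to $r$ in $H-B$.
- **(H4)** Every cut vertex of $H$ is an exit.

By (H1), a component of $F-Y$ is either an *untouched* component of $F$ or a *limb*. A limb is joined to $Y$ by exactly one edge of $F$, whose end in $Y$ is its *base*. For $v\in Y$, let $\hat v$ consist of $v$ and all limbs based at $v$.

Suppose a path joins $\hat u$ to $\hat v$, where $u\ne v$, and has all its inner vertices in untouched components. Reroute it so that it meets each such component in at most one path of $F$. Then extend its ends through the limbs, along $F$, to $u$ and $v$. We call the result a *link* from $u$ to $v$.

To *add* a link, add every new blob that it meets as a transit blob, and direct its edges between blobs from $u$ towards $v$. This preserves (H1).

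### 7.2 The two steps

**Step A: enter a limb.** Follow $F$ from the base $v_0$ into the limb, along $v_0v_1\dots v_k$. Stop when $v_k$ has $F$-degree 1 or lies in a web $D$. Add the blobs of $v_1,\dots,v_k$ as special blobs, with arcs $v_iv_{i-1}$.

Assign positions to the vertices of $Y$.

- The vertices of $D-v_k$, if $D$ exists, have position $k+1$.
- The vertex $v_i$ has position $i$, for $i\ge1$.
- The vertex $v_0$ has position 0, unless it is an exit.
- All other vertices have position $-1$.

A non-exit is never the base of two limbs. This is clear in webs and circuits, and a special single vertex always enters $H$ with one of its $F$-edges, if it has any. So the remaining limbs are based only at positions $-1$ and $k+1$.

A *connector* is a component of $G-\bigcup_v\hat v$, or an edge between two different sets $\hat v$. Its *span* is the open interval between the least and greatest positions of the vertices $v$ whose sets $\hat v$ it touches.

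Let $I$ be the set of occupied positions other than the least and the greatest. For $i\in I$, the graph $G-v_i$ is connected, so some span contains $i$. Choose a minimal family of connectors whose spans cover $I$. Through each, add a link from its greatest position to its least.

By minimality, the upper ends of these spans are distinct, and so are the lower ends. Hence the links use disjoint limbs and disjoint untouched components. Each $v_i$ with $i\ge1$ gains at most one further outgoing arc, and $v_0$ gains none. If $D$ exists, exactly one link starts in $D-v_k$.

**Step B: enter an untouched component.** The input is a component $K$ of $G-Y$ and a vertex $w\in Y$ adjacent to $K$. We require that $|Y|\ge2$ and that $K$ consist of untouched components, not all long. Unless it finds a reducible set, the step creates an arc entering $w$.

In $G[K\cup Y]$, contract each component of $F$ in $K$, identify $Y-w$ to a node $t$, and include an edge $wt$. Let $\beta$ be the block containing $wt$. Since $K$ is connected and adjacent to both $w$ and $t$, the block $\beta$ has further nodes, and neither $w$ nor $t$ is a cut node.

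Choose a node $X$ of $\beta-\{w,t\}$ that is not long, if there is one. Otherwise choose a long $X$ in $\beta$ that separates some component that is not long from $Y$.

Let $A$ be the set of vertices of $X$ adjacent to the component of $G-X$ that contains $Y$. If $|X|\ge2$, then $|A|\ge2$ by 2-connectivity.

For any $p\in A$, split the node $X$ into two adjacent nodes $p$ and $X-p$. This keeps $\beta$ 2-connected, so the new edge lies on a cycle with $wt$. We obtain two paths to $Y$, one from $p$ and one from some $q\in A-p$. One ends at $w$ and the other in $Y-w$. Outside $X$, they pass through disjoint sets of untouched components.

If $|X|=1$, a cycle through $X$ and $wt$ gives such paths with $p=q$.

*Step B1: $X$ is not a circuit.* Choose any $p\in A$, and add its blob $B$ as a special blob. Take a $p$–$q$ path in $F$, and let $a$ be its last vertex in $B$. Add the link from $p$, and the link from $a$ that runs through $q$.

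If $B$ is a web and $a=p$, add a third link from $B-p$ to $Y-B$. It exists because $G-p$ is connected and $p$ has no remaining limb.

*Step B2: $X$ is a circuit.* Call a component of $G-X$ *active* if it avoids $Y$ and contains a component of $F$ that is not long. Let $A'$ be the set of vertices of $X$ adjacent to an active component. Either $A'=\emptyset$ or $|A'|\ge2$. If $X$ is long, then $A'\ne\emptyset$.

If $|A\cup A'|=2$, take $X$ together with all components of $G-X$ that avoid $Y$ and are not active. This set is reducible, and we stop.

Otherwise choose $p\in A$, outside $A'$ if possible. Add $X$ as a special blob, with the two links from $p$ and $q$. Then proceed as follows.

- If $A'=\emptyset$, then $|X|\le5$ and $|A|\ge3$. Add a third link from a vertex of $A-\{p,q\}$ to $Y-X$.
- If $A'\ne\emptyset$, there is a vertex $w'\in A'-\{p,q\}$. Indeed, either $p\notin A'$, or $A\subseteq A'$ and $|A'|\ge3$. An active component adjacent to $w'$ is now a component of $G-Y$. Perform Step B next with this component and $w'$.

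**Order of the steps.** When no next step is prescribed, use Step A if there is a limb. If there is none, use Step B as long as some untouched component is not long. If the root blob is a single vertex, the first step is Step A. So $|Y|\ge2$ whenever Step B is used.

**The invariants are preserved.** Properties (H1) and (H2) follow from the construction.

For any one new link, the new special blobs can reach the old $Y$ without using that link. In Step A they use the path $v_k\dots v_0$. In Step B they use one of the first two links. Walking backwards along a link therefore proves (H3).

For (H4), the new part is connected, and it is attached to the old $Y$ at an exit or at two distinct vertices. So no old non-exit becomes a cut vertex. Now delete a new non-exit $x$.

- If $x$ is in a transit blob, the rest of that blob stays connected to its exit. The earlier part of the link stays connected to its start.
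- If $x$ is in a special web or circuit, the rest of that blob is connected and retains an outgoing arc.
- If $x=v_i$ with $i\in I$, the link whose span contains $i$ bypasses $x$.
- Any other special single vertex has no incoming arc, so no route to the root needs it.

A link with an end at $x$ remains attached at its other end. Thus $H-x$ is connected.

### 7.3 From $H$ to a scheme

Suppose no reducible set was found. When the process ends, all vertices outside $Y$ lie in long circuits. We replace each blob $B$ by a piece $S_B$ of a scheme. Single vertices other than $r$ become ordinary vertices.

**Webs.** A special web has a vertex $a$ with one or two outgoing arcs, and another vertex $y$ with one outgoing arc $g$. It has no other outgoing arcs. For a transit or root web, let $a$ be its exit, let $y$ be any neighbor of $a$ in the web, and let $g=ya$.

Mark the non-poles that have an incoming arc in $H$. By (H1), every bridge of $F$ at a non-pole is such an arc. So Lemma 9 applies. Use its scheme, with $g$ in the role of the added edge. The vertex $a$ keeps its outgoing arcs from $H$.

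**Circuits.** Call a vertex of a circuit $Z$ an *outlet* if it is $r$ or the tail of an arc of $H$. Use the first applicable rule.

1. If an arc enters at a non-outlet $s$, choose an outlet and direct both paths of $Z$ from $s$ to it.
2. If $Z$ is a transit or root blob, keep only its exit in the scheme. Add $Z$ to the final tour, at cost $|Z|\le\frac43(|Z|-1)$.
3. If an arc enters at an outlet $s$ adjacent on $Z$ to another outlet $s'$, direct the path $Z-ss'$ from $s$ to $s'$.
4. Otherwise make $Z$ a tripod, as follows.

By Step B2, rule 1 applies to every special circuit with two outlets. So in rule 4, $Z$ has three outlets and at most five vertices. Two of the outlets are adjacent, so arcs can enter only at the third, which we take as the hub.

For two outlets $u,v$, let $\ell$ be the number of inner vertices on the $u$–$v$ arc of $Z$ that avoids the third outlet. Then $\tau(Z,\{u,v\})\le|Z|-1+\ell$. The three values of $\ell$ sum to $|Z|-3$. Thus $\psi\le4|Z|-6$, and (P2) applies.

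The pieces form a scheme $S$. Each piece is connected and carries all the arcs of $H$ at its blob. So a path of $H$ that avoids $B$ gives a corresponding path of $S$ that avoids $S_B$.

**Counting unfed vertices.** Let $v$ be an ordinary vertex in a blob $B$.

- *Suppose $v$ is an exit.* Take the arc given by (H3). Either it enters at $v$, or it enters the connected graph $S_B-v$, which has an arc into $v$. So $v$ is fed.
- *Suppose $v$ is not an exit and has an in-neighbor in $S_B$.* Within $S_B-v$, this in-neighbor is connected to $r$ or to the tail of an arc leaving the blob. For webs this follows from (S1), and for circuits from rules 1 and 3. So $v$ is fed.
- *Suppose $v$ is not an exit, has no in-neighbor in $S_B$, and is the head of an arc of $H$.* By (H4), the tail of this arc has a path to $r$ in $H-v$. Follow it until it reaches $r$ or $B-v$, and continue along a directed path of $S$. This avoids $v$, so $v$ is fed.

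By (S2) and the circuit rules, the only remaining ordinary vertices are special single vertices with no incoming arc. Such a vertex is the end $v_k$ in Step A or the vertex $p$ in Step B1. At most one of its outgoing arcs is an edge of $F$, and all its $F$-edges lie in $H$. Hence its $F$-degree is at most 1.

So at most $d$ ordinary vertices are unfed. Apply Lemma 3, and add the circuits set aside by rule 2. Then attach the long circuits outside $Y$ one at a time by doubled edges. These additions cost at most 4/3 per new vertex. This proves Proposition 10. ∎

## 8. Proof of Theorem 1

We may assume that $G$ is simple. Use induction on the number of edges.

If $G$ has a cut vertex, combine tours of its blocks. Each block is a contraction of $G$, so their $L$-values sum to at most $L(G)$. The theorem holds directly for $K_2$ and $K_3$.

Now let $G$ be 2-connected with $n\ge4$. If Lemma 6 applies, delete the edge and use induction. Otherwise construct $G'$ and $F$ by Lemma 8, and apply Proposition 10.

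If the proposition returns a reducible set, use (F4) and Lemma 7. If it returns a tour, then (F3) and (F4) give a tour of $G$ of length at most
$$\frac43(n-1)+\frac23\cdot2\big(L(G)-n\big)=\frac43L(G)-\frac43.$$

It remains to check the running time. Each recursive step splits the graph into blocks or passes to one graph with fewer edges. The LP in Lemma 8 has polynomial size. Sections 6 and 7 use only paths, blocks, the orientations of (T2), and cuts of at most three edges. The recursive calls made by one instance of Lemma 9 are on edge-disjoint proper subgraphs.

By (T1), every distribution we use has polynomial support and is computable in polynomial time. For each tripod we take the cheapest outcome in each parity state. In Lemma 3 we take the cheapest outcome overall. The algorithm is therefore deterministic and polynomial. ∎
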